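\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}^{d-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vN}{\boldsymbol{N}}
\newcommand{\p}{\partial}
\newcommand{\epsi}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Higher-order equations in convex domains]{The Dirichlet problem for higher-order elliptic equations in convex domains with unbounded derivatives}
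\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for a scalar elliptic equation of order $2m$ with real constant coefficients in a bounded convex domain $\Omega\subset\bR^d$. For smooth right-hand sides, the derivatives of order $m$ of the solution are known to be bounded when $m=1$, when $d=2$ (Kozlov and Maz'ya), and for the bilaplacian in every dimension (Mayboroda and Maz'ya). We show that for every $m\ge2$ and every $d\ge3$, there is an operator for which they are unbounded. The domain can be a truncated circular cone or a convex polytope. When $m=2$ and $d=3$, the operator is $(D_1^2+D_2^2-D_3^2)^2+\epsi^2D_3^4$ with $\epsi$ small. More generally, the derivatives of order $k\le m$ can be unbounded once $d\ge 2(m-k)+3$. In particular, in convex domains the Miranda--Agmon maximum principle fails when $d\ge5$, and a fourth-order equation can have an unbounded solution when $d\ge7$.
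\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\bR^d$, $d\ge2$, be a bounded convex domain, and let
\begin{equation}\label{eqn-operator}
\cL=(-1)^m\sum_{|\alpha|=2m}a_\alpha D^\alpha,\qquad a_\alpha\in\bR,\qquad \sum_{|\alpha|=2m}a_\alpha\xi^\alpha>0\quad\text{for }\xi\in\bR^d\setminus\{0\}.
\end{equation}
For $f\in C_c^\infty(\Omega)$, we study the boundary value problem
\begin{equation}\label{eqn-main}
\begin{cases}
\cL u=f&\text{in }\,\Omega,\\
u=Du=\cdots=D^{m-1}u=0&\text{on }\,\p\Omega.
\end{cases}
\end{equation}
By a solution we always mean the weak solution in $H^m_0(\Omega)$. The question addressed here is whether the convexity of $\Omega$ forces
\begin{equation}\label{eqn-question}
D^mu\in L_\infty(\Omega).
\end{equation}

For second-order equations the answer is classical. After a linear change of variables, $\cL=-\Delta$. Each boundary point has a supporting half-space, and comparison with a barrier in this half-space gives \eqref{eqn-question}.

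When $m\ge2$ there is no comparison principle, and solutions in non-smooth domains can be much more singular. On Lipschitz domains, Pipher and Verchota \cite{PV95} solved the $L_2$ Dirichlet and regularity problems for all operators \eqref{eqn-operator}. Shen \cite{S06a} extended the solvability of the Dirichlet problem to $2<p<2(d-1)/(d-3)+\delta$ when $d\ge4$. In the opposite direction, the Miranda--Agmon maximum principle fails in some non-convex cones when $d\ge4$; see \cite{MR92}. Maz'ya and Nazarov \cite{MN86} found a fourth-order equation with an unbounded solution outside a thin cone in $\bR^d$, $d\ge8$. For the polyharmonic equation in general open sets, see \cite{MM14} and the recent counterexamples in \cite{Li26}. A survey of the subject is given in \cite{BM15}.

For convex domains, there are two main results. Kozlov and Maz'ya \cite{KM01,KM05} proved \eqref{eqn-question} for every operator \eqref{eqn-operator} when $d=2$. Mayboroda and Maz'ya \cite{MM08} proved it for $\cL=\Delta^2$ in every dimension. For $\Delta^2$ in convex domains, the $L_p$ Dirichlet problem is also solvable for all $p\in[2,\infty)$; see \cite{S06b} and also \cite{KS11}. As noted in \cite{MM08}, the argument of Kozlov and Maz'ya is restricted to the plane, while the proof in \cite{MM08} rests on weighted integral identities for the bilaplacian. To our knowledge, it has remained open whether \eqref{eqn-question} holds for general operators when $d\ge3$, even for fourth-order operators in $\bR^3$.

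We show that the answer is negative for every $m\ge2$ and $d\ge3$. Together with the results above, this gives the following classification:
\begin{quote}
\emph{Property \eqref{eqn-question} holds for all operators \eqref{eqn-operator}, all bounded convex domains, and all $f\in C_c^\infty(\Omega)$ if and only if $m=1$ or $d=2$.}
\end{quote}
Our solutions behave like $|x|^{\lambda}$ near a vertex, with $\re\lambda$ as close to $m+1-d/2$ as we wish. Thus the loss of regularity increases with the dimension. For $m=2$ and $d=3$, the Hessian grows almost like $|x|^{-1/2}$.

The main task is to find a convex cone and a homogeneous solution in it with $\re\lambda<m$. The known examples in non-convex cones come from removing a thin cone from the whole space, which is not possible here. Instead we fix the cone $\{x_d>|x'|\}$ and let the operator degenerate, so that one of its factors tends to the square of the wave operator. The boundary of the cone is characteristic for the limit. The Dirichlet conditions then reduce to an equation in which a regular term competes with a fractional power of the small parameter, and the two balance exactly when $\re\lambda=m+1-d/2$. This produces non-real exponents accumulating on that line. A duality argument then turns them into lower bounds for solutions of \eqref{eqn-main}.

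The auxiliary tools are standard. Operator pencils in cones go back to Kondrat'ev \cite{K67}; see also \cite{KMR01}. Detecting a singularity by pairing with a singular solution of the adjoint problem is due to Maz'ya and Plamenevskii \cite{MP77}. Building solutions from those of second-order factors is a classical device in anisotropic elasticity.

\section{Notations and main results}

\subsection{Notations and function spaces}
We write $x=(x',x_d)\in\bR^{d-1}\times\bR$ and $\Delta'=D_1^2+\cdots+D_{d-1}^2$. By $D^ku$ we denote the array of all derivatives of order $k$. Balls $B_r$ are centered at the origin, and
\[
A_r:=\{r<|x|<2r\},\qquad A_r^*:=\{r/2<|x|<4r\}.
\]
For an open subset $G$ of $\bR^d$ or of the unit sphere $\bS$, the space $H^m_0(G)$ is the closure of $C_c^\infty(G)$ in the $H^m$ norm. Its elements are complex-valued and are extended by zero outside $G$.

We write $\cL=(-1)^m\sum_{|\alpha|=|\beta|=m}a_{\alpha\beta}D^{\alpha+\beta}$ with real $a_{\alpha\beta}=a_{\beta\alpha}$, and set
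\[
\fa[u,v]:=\sum_{|\alpha|=|\beta|=m}a_{\alpha\beta}\int D^\alpha u\,\overline{D^\beta v}\,dx.
\]
By \eqref{eqn-operator} and Plancherel's theorem, there is a constant $\nu>0$ such that
\begin{equation}\label{eqn-coercive}
\fa[u,u]\ge\nu\|D^mu\|_{L_2(\bR^d)}^2\qquad\forall u\in H^m(\bR^d).
\end{equation}
Hence, by the Lax--Milgram theorem, the equation $\cL u=f$ has a unique solution $u\in H^m_0(\Omega)$ for each $f$ in the dual of $H^m_0(\Omega)$.

The non-tangential maximal function of a continuous function $h$ on $\Omega$ is
\[
\vN(h)(x):=\sup\big\{|h(y)|:y\in\Omega,\ |y-x|\le M\dist(y,\p\Omega)\big\},\qquad x\in\p\Omega,
\]
where $M$ is a sufficiently large constant depending on the Lipschitz character of $\Omega$.

Let $\cK\subset\{x_d>0\}$ be an open cone with vertex at the origin, and let $\omega=\cK\cap\bS$. We call $\mu\in\bC$ an \emph{exponent} of $(\cL,\cK)$ if there is a nonzero $U\in H^m_0(\omega)$ such that
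\begin{equation}\label{eqn-exponent}
\cL\big(|x|^{\lambda}U(x/|x|)\big)=0\quad\text{in }\,\cK,\qquad\text{where}\quad\lambda=m-\frac d2+\mu.
\end{equation}
With this normalization, the solution has finite energy near the vertex when $\re\mu>0$, and its derivatives of order $m$ are unbounded there when $\re\mu<d/2$.

\subsection{Assumptions and main results}
Let
\[
\cK_0:=\{x\in\bR^d:x_d>|x'|\}.
\]
All our domains are of the following type.

\begin{assumption}\label{ass-domain}
We have $\Omega=\cK\cap\{x_d<1\}$, where $\cK\subset\cK_0$ is a nonempty open convex cone with vertex at the origin.
\end{assumption}

For $m\ge2$, $\epsi>0$, and positive numbers $b_1,\ldots,b_{m-2}$, we define
\begin{equation}\label{eqn-Leps}
\cL_\epsi:=(-1)^m\Big((\Delta'-D_d^2)^2+\epsi^2D_d^4\Big)\prod_{j=1}^{m-2}\big(\Delta'+b_jD_d^2\big).
\end{equation}
The product is empty when $m=2$. The symbol of $\cL_\epsi$ is
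\[
\Big((|\xi'|^2-\xi_d^2)^2+\epsi^2\xi_d^4\Big)\prod_{j=1}^{m-2}\big(|\xi'|^2+b_j\xi_d^2\big),
\]
so $\cL_\epsi$ satisfies \eqref{eqn-operator}.

\begin{theorem}\label{thm-main}
Let $d\ge3$ and $m\ge2$. There are positive numbers $b_1,\ldots,b_{m-2}$, depending only on $d$ and $m$, with the following property. For any $\eta>0$, there exists $\epsi_0=\epsi_0(d,m,\eta)>0$ such that the following hold for every $\epsi\in(0,\epsi_0)$.
\begin{enumerate}[$(a)$]
\item (Circular cone) Let $\Omega=\cK_0\cap\{x_d<1\}$. There is a real-valued $f\in C_c^\infty(\Omega)$ such that the solution to \eqref{eqn-main} with $\cL=\cL_\epsi$ satisfies
\begin{equation}\label{eqn-lower}
\|D^ku\|_{L_2(\Omega\cap B_r)}\ge c\,r^{m-k+1+\eta},\qquad k=0,\ldots,m,
\end{equation}
for some $c>0$ and all sufficiently small $r>0$.
\item (Polytope) The same conclusion holds in some convex polytope $\Omega$ which satisfies Assumption \ref{ass-domain} and may depend on $\epsi$ and $\eta$.
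\end{enumerate}
In particular, if $\eta<1/2$, then $D^mu\notin L_\infty(\Omega)$.
\end{theorem}

The next theorem gives the consequences for integrability and for boundary value problems.

\begin{theorem}\label{thm-Lp}
Let $m\ge2$, $0\le k\le m$, and $\kappa:=d-2-2(m-k)\ge1$. Let $\cL_\epsi$ be as in Theorem \ref{thm-main}. For each $p$ in the range stated below and every sufficiently small $\epsi$, the following hold both in the truncated circular cone and in some convex polytope.
\begin{enumerate}[$(a)$]
\item (Poisson problem) If $2d/\kappa<p\le\infty$, there is $f\in C_c^\infty(\Omega)$ such that the solution to \eqref{eqn-main} with $\cL=\cL_\epsi$ has $D^ku\notin L_p(\Omega)$.
\item (Smooth boundary data) If $2(d-1)/\kappa<p\le\infty$, there is $g\in C^\infty(\bR^d)$ such that the solution to
\[
\cL_\epsi v=0\quad\text{in }\,\Omega,\qquad v-g\in H^m_0(\Omega)
\]
has $\vN(D^kv)\notin L_p(\p\Omega)$.
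\end{enumerate}
\end{theorem}

\begin{remark}
We list three cases of Theorem \ref{thm-Lp}.
\begin{enumerate}[(i)]
\item For $k=m$ and $d\ge3$, the estimate in the $L_p$ regularity problem fails when $p>2(d-1)/(d-2)$. In a convex polyhedron in $\bR^3$, the solution of a fourth-order equation need not belong to $W^2_p$ for any given $p>6$.
\item For $k=m-1$ and $d\ge5$, the estimate in the $L_p$ Dirichlet problem fails when $p>2(d-1)/(d-4)$. The case $p=\infty$ shows that the Miranda--Agmon maximum principle fails.
\item For $k=0$ and $d\ge2m+3$, the solution to \eqref{eqn-main} is unbounded near the vertex, although the complement of $\Omega$ contains a half-space through this point. Consequently, the Green function does not satisfy $|G(x,y)|\le C|x-y|^{2m-d}$. For $m=2$, this lowers the dimension in the example of \cite{MN86} from eight to seven, and the domain is now convex.
\end{enumerate}
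\end{remark}

\begin{remark}
For $k=m$, the restriction $d\ge3$ is optimal by \cite{KM01}. For $k<m$, recall that in a cone which is the region above a graph and is smooth away from the vertex, there are no exponents with $|\re\mu|\le1/2$; see \cite[Chapter 11]{KMR01}. Hence a finite-energy homogeneous solution in such a cone has bounded derivatives of order $k$ near the vertex when $d\le2(m-k)+1$. We do not decide the remaining dimension $d=2(m-k)+2$. We also make no assertion about the particular operator $(-\Delta)^m$.
\end{remark}

Both theorems are derived from the following description of the exponents.

\begin{theorem}\label{thm-exponent}
Let $d\ge2$, $m\ge2$, and $\sigma\in\bR\setminus\{0\}$. There are positive numbers $b_1,\ldots,b_{m-2}$, depending only on $d$, $m$, and $\sigma$, such that for every sufficiently small $\epsi>0$, the pair $(\cL_\epsi,\cK_0)$ has an exponent $\mu_\epsi$, and
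\[
\mu_\epsi\to1+i\sigma\quad\text{as }\,\epsi\to0.
\]
\end{theorem}

In Section \ref{sec-prelim}, we collect local estimates and two properties of exponents. Theorem \ref{thm-exponent} is proved in Section \ref{sec-cone}. Section \ref{sec-lower} contains the duality argument and the proofs of Theorems \ref{thm-main} and \ref{thm-Lp}. The Caccioppoli inequality that we use is proved in Appendix \ref{app-cacc}.

\section{Preliminary}\label{sec-prelim}

\subsection{Local estimates near the vertex}
Let $A$ be either $A_r$ or $A_r^*$, and suppose that $u\in H^m(A)$ vanishes in $A\cap\{x_d<0\}$. The set $A$ is connected, and every derivative of $u$ vanishes on half of it. Applying the Poincar\'e inequality repeatedly, we get
\begin{equation}\label{eqn-poincare}
r^j\|D^ju\|_{L_2(A)}\le Cr^k\|D^ku\|_{L_2(A)},\qquad 0\le j\le k\le m,
\end{equation}
where $C=C(d,m)$. For solutions, we also have the usual reverse inequality.

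\begin{lemma}\label{lem-cacc}
Suppose that $u\in H^m_0(\Omega)$ and $\cL u=0$ in $\Omega\cap A_r^*$. Then
\[
\|D^mu\|_{L_2(A_r)}\le Cr^{-m}\|u\|_{L_2(A_r^*)},
\]
where $C$ depends only on $\cL$.
\end{lemma}

See Appendix \ref{app-cacc} for the proof.

\subsection{Symmetry and stability of exponents}
The following facts belong to the general theory in \cite{K67,KMR01}. We include a proof since our cones need not be smooth.

\begin{lemma}\label{lem-pencil}
Let $\cL$ satisfy \eqref{eqn-operator}, let $\cK\subset\{x_d>0\}$ be an open cone, and let $\mu_0$ be an exponent of $(\cL,\cK)$.
\begin{enumerate}[$(a)$]
\item The number $-\overline{\mu_0}$ is also an exponent of $(\cL,\cK)$.
\item Suppose that $\cK_1\subset\cK_2\subset\cdots$ are open cones whose union is $\cK$. Then for any $\delta>0$ and all sufficiently large $j$, the pair $(\cL,\cK_j)$ has an exponent $\mu$ with $|\mu-\mu_0|\le\delta$.
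\end{enumerate}
\end{lemma}

\begin{proof}
For a function $U$ on $\bS$, write $U_\mu(x):=|x|^{m-d/2+\mu}U(x/|x|)$. In polar coordinates,
\[
\cL U_\mu=|x|^{-m-d/2+\mu}(\cA(\mu)U)(x/|x|),
\]
where $\cA(\mu)$ is a differential operator of order $2m$ on $\bS$ which depends polynomially on $\mu$. Each factor of $\mu$ uses up one derivative, so $\cA(\mu)-\cA(0)$ has order at most $2m-1$. For $U,V\in C_c^\infty(\omega)$, we have
\begin{equation}\label{eqn-form}
\int_{\bS}\cA(\mu)U\,\overline V=\sum_{|\alpha|=|\beta|=m}a_{\alpha\beta}\int_{\bS}D^\alpha U_\mu\,\overline{D^\beta V_{-\overline\mu}}.
\end{equation}
Indeed, the difference between $\cL U_\mu\,\overline{V_{-\overline\mu}}$ and $\sum a_{\alpha\beta}D^\alpha U_\mu\,\overline{D^\beta V_{-\overline\mu}}$ is the divergence of a vector field which is homogeneous of degree $1-d$. Such a field has the same flux through all spheres centered at the origin, so its divergence has integral zero over $\bS$.

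Take a nonzero real $\zeta\in C_c^\infty(\bR)$ and apply \eqref{eqn-coercive} to $\zeta(R^{-1}\log|x|)U_0(x)$. Dividing by $R$, letting $R\to\infty$, and using \eqref{eqn-form} and \eqref{eqn-poincare}, we obtain
\[
\int_{\bS}\cA(0)U\,\overline U\ge\nu\int_{\bS}|D^mU_0|^2\ge c\|U\|_{H^m(\bS)}^2.
\]
Thus the form of $\cA(0)$ is an equivalent inner product on $H:=H^m_0(\omega)$. With respect to it, the form \eqref{eqn-form} is represented by an operator $I+T(\mu)$. Here $T(\mu)$ is a polynomial in $\mu$ with compact coefficients and $T(0)=0$. By \eqref{eqn-form}, $T(\mu)^*=T(-\overline\mu)$.

A number $\mu$ is an exponent exactly when $I+T(\mu)$ has a nontrivial kernel. Therefore $(a)$ follows from the Fredholm alternative.

We turn to $(b)$. By the analytic Fredholm theorem, the exponents are isolated. After decreasing $\delta$, we may assume that $I+T(\mu)$ is invertible on the circle $|\mu-\mu_0|=\delta$. Let $\Pi_j$ be the orthogonal projection of $H$ onto $H^m_0(\cK_j\cap\bS)$. Then $\Pi_j\to I$ strongly. By compactness,
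\[
T_j(\mu):=\Pi_jT(\mu)\Pi_j\to T(\mu)
\]
in the operator norm, locally uniformly in $\mu$. Moreover, $\mu$ is an exponent of $(\cL,\cK_j)$ exactly when $I+T_j(\mu)$ is not invertible.

Suppose that for infinitely many $j$ there is no such $\mu$ in the disc $|\mu-\mu_0|\le\delta$. Along this subsequence, $(I+T_j(\mu))^{-1}$ is holomorphic in the disc, and for large $j$ it is uniformly bounded on the boundary circle. By the maximum principle, it is uniformly bounded at $\mu_0$. Passing to the limit, we see that $I+T(\mu_0)$ is injective, which is a contradiction.
\end{proof}

\section{Homogeneous solutions in the circular cone}\label{sec-cone}

In this section we prove Theorem \ref{thm-exponent}. Throughout the section, $\mu$ is non-real and $\lambda=m-d/2+\mu$.

\subsection{Reduction to a determinant}
We factor \eqref{eqn-Leps} as
\begin{equation}\label{eqn-factor}
\cL_\epsi=(-1)^m\prod_{j=1}^m\big(\Delta'-t_jD_d^2\big),\qquad t_1=1+i\epsi,\quad t_2=1-i\epsi,\quad t_{j+2}=-b_j.
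\end{equation}
Note that none of the numbers $t_j$ lies in $[0,\infty)$. Set
\begin{equation}\label{eqn-abc}
a=-\frac\lambda2,\qquad b=\frac{1-\lambda}2,\qquad c=\frac{d-1}2,\qquad \gamma:=c-a-b=\mu+m-1.
\end{equation}
The numbers $a$, $b$, $c-a$, $c-b$, and $\gamma$ are all non-real. We use the normalized hypergeometric function
\[
h(t):=\frac{\Gamma(c-a)\Gamma(c-b)}{\Gamma(c)\Gamma(\gamma)}\,{}_2F_1(a,b;c;t),
\]
which is holomorphic in $t\in\bC\setminus[1,\infty)$ and in $\mu\in\bC\setminus\bR$. Its Taylor coefficients $h_n$ at $t=0$ are all nonzero, and they satisfy
\begin{equation}\label{eqn-recursion}
2(n+1)(2n+d-1)h_{n+1}=(\lambda-2n)(\lambda-2n-1)h_n.
\end{equation}

For $t\in\bC\setminus[0,\infty)$, define
\[
w_t(x):=x_d^\lambda\,h\big(t|x'|^2/x_d^2\big).
\]
This function is real analytic in $\{x_d>0\}$ and homogeneous of degree $\lambda$. Since
\[
\Delta'|x'|^{2n+2}=2(n+1)(2n+d-1)|x'|^{2n},
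\]
the relation \eqref{eqn-recursion} gives $(\Delta'-tD_d^2)w_t=0$ near the positive $x_d$-axis. By analyticity, the same holds in all of $\{x_d>0\}$.

Let $\vartheta=t\,d/dt$ and
\[
V(t):=\big(h(t),\vartheta h(t),\ldots,\vartheta^{m-1}h(t)\big)^{\top}\in\bC^m.
\]

\begin{lemma}\label{lem-det}
Suppose that $t_1,\ldots,t_m$ are distinct. If $\mu$ is a non-real zero of
\[
\mathcal D_\epsi(\mu):=\det\big(V(t_1),\ldots,V(t_m)\big),
\]
then $\mu$ is an exponent of $(\cL_\epsi,\cK_0)$.
\end{lemma}

\begin{proof}
Take $(c_1,\ldots,c_m)\ne0$ such that $\sum_jc_jV(t_j)=0$, and let
\[
w:=\sum_{j=1}^mc_jw_{t_j}=x_d^\lambda\,\Phi\big(|x'|^2/x_d^2\big),\qquad\Phi(s):=\sum_{j=1}^mc_jh(t_js).
\]
The factors in \eqref{eqn-factor} commute, so $\cL_\epsi w=0$. By the choice of $c_j$,
\[
(s\,d/ds)^k\Phi(1)=0,\qquad k=0,\ldots,m-1.
\]
Hence $\Phi$ vanishes to order $m$ at $s=1$, and the restriction of $w$ to $\cK_0\cap\bS$ belongs to $H^m_0(\cK_0\cap\bS)$.

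It remains to check that $w\not\equiv0$. The $n$th Taylor coefficient of $\Phi$ at $s=0$ is $h_n\sum_jc_jt_j^n$. Since $h_n\ne0$ and the Vandermonde determinant of $t_1,\ldots,t_m$ is nonzero, one of the first $m$ coefficients does not vanish.
\end{proof}

\subsection{Expansion at the characteristic boundary}
We need the behavior of $V(t)$ near $t=1$. Write $t=1-\tau$. For $|\tau|<1$ and $|\arg\tau|<\pi$, the Gauss connection formula (see \cite[\S15.10]{DLMF}) reads
\begin{equation}\label{eqn-gauss}
h(1-\tau)=G_0(\tau)+K\tau^\gamma G_1(\tau),
\end{equation}
where
\[
G_0(\tau)={}_2F_1(a,b;1-\gamma;\tau),\qquad G_1(\tau)={}_2F_1(c-a,c-b;1+\gamma;\tau),
\]
and
\[
K=\frac{\Gamma(-\gamma)\Gamma(c-a)\Gamma(c-b)}{\Gamma(\gamma)\Gamma(a)\Gamma(b)}\ne0.
\]
Let $e:=(0,\ldots,0,1)^\top\in\bC^m$.

\begin{lemma}\label{lem-expansion}
There are vectors $W_0,W_1\in\bC^m$ and a number $K_1\ne0$, all depending holomorphically on $\mu\in\bC\setminus\bR$, such that
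\begin{equation}\label{eqn-expansion}
V(1-\tau)=W_0+\tau W_1+K_1\tau^\mu e+O\big(|\tau|^2+|\tau|^{1+\re\mu}\big)
\end{equation}
as $\tau\to0$ with $|\arg\tau|\le\pi/2$, locally uniformly in $\mu$. Furthermore, each of the pairs $\{W_0,W_1\}$ and $\{W_0,e\}$ is linearly independent.
\end{lemma}

\begin{proof}
In the variable $\tau$, we have $\vartheta=-(1-\tau)\,d/d\tau$. Let $W_0+\tau W_1$ be the first-order Taylor polynomial at $\tau=0$ of the holomorphic vector $(G_0,\vartheta G_0,\ldots,\vartheta^{m-1}G_0)^\top$. For the second term in \eqref{eqn-gauss},
\[
\vartheta^k\big(\tau^\gamma G_1\big)=(-1)^k\gamma(\gamma-1)\cdots(\gamma-k+1)\,\tau^{\gamma-k}\big(1+O(|\tau|)\big).
\]
Recall that $\gamma=\mu+m-1$. When $k\le m-2$, the right-hand side is $O(|\tau|^{1+\re\mu})$. When $k=m-1$, its leading power is $\tau^\mu$. This gives \eqref{eqn-expansion} with
\[
K_1=(-1)^{m-1}K\gamma(\gamma-1)\cdots(\gamma-m+2)\ne0.
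\]

The first entry of $W_0$ is $G_0(0)=1$. Since $m\ge2$, the vectors $W_0$ and $e$ are linearly independent. For the other pair, let
\[
g_1:=G_0'(0)=\frac{ab}{1-\gamma},\qquad g_2:=G_0''(0)=\frac{a(a+1)b(b+1)}{(1-\gamma)(2-\gamma)}.
\]
The first two entries of $W_0$ are $(1,-g_1)$, and those of $W_1$ are $(g_1,g_1-g_2)$. The corresponding minor equals
\begin{equation}\label{eqn-minor}
\begin{split}
g_1+g_1^2-g_2&=\frac{ab(1-\gamma-a)(1-\gamma-b)}{(1-\gamma)^2(2-\gamma)}\\
&=\frac{\lambda(\lambda-1)(\lambda+d-4)(\lambda+d-3)}{16(1-\gamma)^2(2-\gamma)}.
\end{split}
\end{equation}
It is nonzero because $\lambda$ is not real.
\end{proof}

\subsection{Proof of Theorem \ref{thm-exponent}}
Let $\mu_0=1+i\sigma$.

\textbf{Step 1: choice of $b_1,\ldots,b_{m-2}$.} Define
\begin{align*}
P(\mu)&:=\det\big(W_0,W_1,V(t_3),\ldots,V(t_m)\big),\\
Q(\mu)&:=K_1\sin(\pi\mu/2)\det\big(W_0,e,V(t_3),\ldots,V(t_m)\big).
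\end{align*}
We claim that $t_3,\ldots,t_m<0$ can be chosen so that
\begin{equation}\label{eqn-nonzero}
P(\mu_0)\ne0\quad\text{and}\quad Q(\mu_0)\ne0.
\end{equation}
Note that $\sin(\pi\mu_0/2)=\cosh(\pi\sigma/2)\ne0$. When $m=2$, the claim is then contained in Lemma \ref{lem-expansion}.

Let $m\ge3$ and fix $\mu=\mu_0$. The vectors $V(t)$, $t<0$, span $\bC^m$. Otherwise, there would be a nonzero polynomial $q$ such that $q(\vartheta)h=0$ on $(-\infty,0)$. This would give $q(n)h_n=0$ for all $n\ge0$, which is impossible.

It follows that each of the two independent pairs in Lemma \ref{lem-expansion} can be completed to a basis by vectors $V(t)$ with $t<0$. Thus $P(\mu_0)$ and $Q(\mu_0)$ are real analytic functions of $(t_3,\ldots,t_m)\in(-\infty,0)^{m-2}$, and neither of them vanishes identically. Their product is therefore nonzero at some point, which proves the claim.

We fix such a point and put $b_j=-t_{j+2}$. By \eqref{eqn-nonzero}, the numbers $t_3,\ldots,t_m$ are distinct. Hence so are $t_1,\ldots,t_m$.

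\textbf{Step 2: asymptotics of the determinant.} Let $\ell:=\log(1/\epsi)$. Fix $C_0>0$, and consider $\mu$ in a small fixed neighborhood of $\mu_0$ such that
\begin{equation}\label{eqn-strip}
|\re\mu-1|\le C_0/\ell.
\end{equation}
Then $|\epsi^{\mu-1}|\le e^{C_0}$. The points $t_1$ and $t_2$ correspond to $\tau=-i\epsi$ and $\tau=i\epsi$, and
\[
\frac{(i\epsi)^\mu-(-i\epsi)^\mu}{2i\epsi}=\epsi^{\mu-1}\sin(\pi\mu/2).
\]
Therefore, by \eqref{eqn-expansion},
\begin{align*}
V(t_1)&=W_0+O(\epsi),\\
\frac{V(t_2)-V(t_1)}{2i\epsi}&=W_1+K_1\sin(\pi\mu/2)\,\epsi^{\mu-1}e+O(\epsi).
\end{align*}
Subtracting the first column of $\mathcal D_\epsi$ from the second, we obtain
\begin{equation}\label{eqn-asymptotic}
\frac{\mathcal D_\epsi(\mu)}{2i\epsi}=P(\mu)+Q(\mu)\epsi^{\mu-1}+O(\epsi),
\end{equation}
uniformly for such $\mu$.

\textbf{Step 3: existence of a zero.} By \eqref{eqn-nonzero}, there is $z_0\in\bC$ with $e^{z_0}=-Q(\mu_0)/P(\mu_0)$. Choose an integer $n_\epsi$ such that $|2\pi n_\epsi-\sigma\ell|\le\pi$, and set
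\[
\mu(z):=1+\frac{z_0+2\pi in_\epsi+z}{\ell},\qquad|z|\le1.
\]
Then $\mu(z)\to\mu_0$ uniformly as $\epsi\to0$, and \eqref{eqn-strip} holds with $C_0=|z_0|+1$. Moreover,
\[
\epsi^{\mu(z)-1}=e^{-z_0-z}=-\frac{P(\mu_0)}{Q(\mu_0)}e^{-z}.
\]
It follows from \eqref{eqn-asymptotic} that
\[
\frac{\mathcal D_\epsi(\mu(z))}{2i\epsi}\to P(\mu_0)\big(1-e^{-z}\big)\quad\text{uniformly for }\,|z|\le1.
\]
The functions on the left are holomorphic in $z$, and the limit has a simple zero at $z=0$. By Hurwitz's theorem, for every sufficiently small $\epsi$ there is $z_\epsi$ with $\mathcal D_\epsi(\mu(z_\epsi))=0$, and $z_\epsi\to0$. By Lemma \ref{lem-det}, $\mu_\epsi:=\mu(z_\epsi)$ is an exponent of $(\cL_\epsi,\cK_0)$. This completes the proof. \qed

\begin{remark}
When $m=2$, the equation $P(\mu)+Q(\mu)\epsi^{\mu-1}=0$ is explicit. By \eqref{eqn-minor} and the duplication formula for the gamma function, it takes the form
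\[
\Big(\frac\epsi4\Big)^{\mu-1}\sin\frac{\pi\mu}2=\frac{\Gamma(\mu)\,\Gamma(d/2-\mu)}{\Gamma(2-\mu)\,\Gamma(d/2-2+\mu)}.
\]
The right-hand side has modulus one at $\mu=1+i\sigma$. Hence
\[
\re\mu_\epsi=1+\frac{\log\cosh(\pi\sigma/2)+o(1)}{\log(1/\epsi)},
\]
and the exponents approach the line $\re\mu=1$ from the right. When $d=2$, this line is $\re\lambda=m$, in agreement with the theorem of Kozlov and Maz'ya. When $d\ge3$, it lies strictly to the left of $\re\lambda=m$.
\end{remark}

\section{Unbounded derivatives in convex domains}\label{sec-lower}

\subsection{A lower bound by duality}
Multiplying a homogeneous solution by a cut-off function gives a singular solution whose right-hand side reaches the boundary. To obtain a right-hand side in $C_c^\infty(\Omega)$, we test the equation with a singular solution of the adjoint problem.

\begin{proposition}\label{prop-lower}
Let $\cL$ satisfy \eqref{eqn-operator}, and let $\Omega$ satisfy Assumption \ref{ass-domain}. Suppose that $(\cL,\cK)$ has an exponent $\mu$ with $\re\mu>0$. Then there is a real-valued $f\in C_c^\infty(\Omega)$ such that the solution to \eqref{eqn-main} satisfies
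\begin{equation}\label{eqn-shell}
\|D^ku\|_{L_2(A_r^*)}\ge c\,r^{m-k+\re\mu},\qquad k=0,\ldots,m,
\end{equation}
for some $c>0$ and all sufficiently small $r>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-pencil} $(a)$, there is a nonzero $U\in H^m_0(\omega)$ such that
\[
Z(x):=|x|^{m-d/2-\overline\mu}\,U(x/|x|)
\]
satisfies $\cL Z=0$ in $\cK$. By homogeneity and \eqref{eqn-poincare}, there is $c_0>0$ such that
\begin{equation}\label{eqn-Z}
\|D^mZ\|_{L_2(A_r)}=c_0r^{-\re\mu}\qquad\forall r>0.
\end{equation}

Take a radial function $\chi\in C_c^\infty(B_{1/2})$ which equals one in $B_{1/4}$. Also take a smooth radial function $\chi_1$ which vanishes near the origin and equals one outside $B_{1/8}$. For $\varphi\in C_c^\infty(\Omega)$, the function $(1-\chi_1)\varphi$ is supported in the region where $\chi Z=Z$. Hence
\[
|\fa[\chi Z,\varphi]|=|\fa[\chi Z,\chi_1\varphi]|\le C\|\varphi\|_{H^m(\Omega)}.
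\]
Thus there is $w_0\in H^m_0(\Omega)$ such that $\cL w_0=\cL(\chi Z)$ in $\Omega$. Let $w:=\chi Z-w_0$. Then $\cL w=0$ in $\Omega$, and by \eqref{eqn-Z},
\begin{equation}\label{eqn-w}
\|D^mw\|_{L_2(A_r)}\le Cr^{-\re\mu}\qquad\text{for }\,r<1/8.
\end{equation}
By \eqref{eqn-Z} again, $\chi Z\notin H^m(\Omega)$. Therefore $w\not\equiv0$, and we can choose a real-valued $f\in C_c^\infty(\Omega)$ with
\[
I:=\int_\Omega f\,\overline w\,dx\ne0.
\]
Let $u$ be the corresponding solution to \eqref{eqn-main}.

Let $r<1/8$ be so small that $f=0$ in $B_{4r}$. Take a smooth radial function $\zeta$ such that
\[
\zeta=0\ \text{ in }B_r,\qquad\zeta=1\ \text{ outside }B_{2r},\qquad|D^j\zeta|\le Cr^{-j}\ \text{ for }j\le m.
\]
Since $\zeta w\in H^m_0(\Omega)$, we have $\fa[u,\zeta w]=I$. On the other hand, $\zeta u$ is a limit in $H^m$ of functions in $C_c^\infty(\Omega)$ which vanish in $B_r$, and $w\in H^m(\Omega\setminus\overline{B_r})$. Hence $\fa[\zeta u,w]=0$.

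In the difference of these two identities, every remaining term contains a derivative of $\zeta$, so it is supported in $\overline{A_r}$. Using \eqref{eqn-poincare} for $u$ and $w$, and then \eqref{eqn-w}, we get
\begin{align*}
|I|&\le C\sum_{i,j=0}^mr^{i+j-2m}\|D^iu\|_{L_2(A_r)}\|D^jw\|_{L_2(A_r)}\\
&\le C\|D^mu\|_{L_2(A_r)}\|D^mw\|_{L_2(A_r)}\le Cr^{-\re\mu}\|D^mu\|_{L_2(A_r)}.
\end{align*}
Finally, by Lemma \ref{lem-cacc} and \eqref{eqn-poincare},
\[
c\,r^{\re\mu}\le\|D^mu\|_{L_2(A_r)}\le Cr^{-m}\|u\|_{L_2(A_r^*)}\le Cr^{k-m}\|D^ku\|_{L_2(A_r^*)}.
\]
This is \eqref{eqn-shell}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
We take $b_1,\ldots,b_{m-2}$ from Theorem \ref{thm-exponent} with $\sigma=1$. Given $\eta>0$, for every sufficiently small $\epsi$, the pair $(\cL_\epsi,\cK_0)$ has an exponent $\mu$ satisfying
\begin{equation}\label{eqn-window}
0<\re\mu<1+\eta.
\end{equation}
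Since $A_{r/4}^*\subset B_r$, assertion $(a)$ follows from Proposition \ref{prop-lower}.

For $(b)$, let $P_1\subset P_2\subset\cdots$ be open convex polytopes whose union is the open unit ball of $\bR^{d-1}$, and let
\[
\cK_j:=\{x:x_d>0,\ x'/x_d\in P_j\}.
\]
These cones increase to $\cK_0$. By Lemma \ref{lem-pencil} $(b)$, for large $j$ the pair $(\cL_\epsi,\cK_j)$ also has an exponent satisfying \eqref{eqn-window}. We now apply Proposition \ref{prop-lower} in the convex polytope $\cK_j\cap\{x_d<1\}$.

If $D^mu$ were bounded, the left-hand side of \eqref{eqn-lower} with $k=m$ would be at most $Cr^{d/2}$. This is impossible when $d\ge3$ and $\eta<1/2$. \qed

\subsection{Proof of Theorem \ref{thm-Lp}}
Note that $m-k+1=(d-\kappa)/2$, and that $p>2$ in both cases.

To prove $(a)$, choose $\eta>0$ such that $\eta+d/p<\kappa/2$, and take $u$ from Theorem \ref{thm-main}. If $D^ku\in L_p(\Omega)$, then \eqref{eqn-lower} and H\"older's inequality give
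\[
c\,r^{(d-\kappa)/2+\eta}\le\|D^ku\|_{L_2(\Omega\cap B_r)}\le Cr^{d/2-d/p}.
\]
Letting $r\to0$, we reach a contradiction.

To prove $(b)$, choose $\eta>0$ such that $\eta+(d-1)/p<\kappa/2$, and take $f$ and $u$ from Theorem \ref{thm-main}. Let $g\in C^\infty(\bR^d)$ be the convolution of $f$ with a fundamental solution of $\cL_\epsi$, and let $v:=g-u$. Then $\cL_\epsi v=0$ in $\Omega$ and $v-g\in H^m_0(\Omega)$. Since $D^kg$ is bounded in $\Omega$ and $\eta<\kappa/2$, it follows from \eqref{eqn-lower} that for small $r$,
\begin{equation}\label{eqn-v}
\|D^kv\|_{L_2(\Omega\cap B_r)}\ge c\,r^{(d-\kappa)/2+\eta}.
\end{equation}

Near the origin, $\Omega$ is the region above a Lipschitz graph. For small $r$, every point of $\Omega\cap B_r$ lies in the non-tangential region of the boundary point vertically below it. Integrating along vertical segments and using H\"older's inequality, we have
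\[
\|D^kv\|_{L_2(\Omega\cap B_r)}\le Cr^{1/2}\|\vN(D^kv)\|_{L_2(\p\Omega\cap B_r)}\le Cr^{d/2-(d-1)/p}\|\vN(D^kv)\|_{L_p(\p\Omega)}.
\]
Comparing this with \eqref{eqn-v} as $r\to0$, we conclude that $\vN(D^kv)\notin L_p(\p\Omega)$. \qed

\appendix

\section{Proof of Lemma \ref{lem-cacc}}\label{app-cacc}

By scaling, we may assume $r=1$. For $n\ge0$, let
\[
E_n:=\big\{(1+2^{-n})/2<|x|<4-2^{1-n}\big\},
\]
so that $E_0=A_1$ and $E_n\subset A_1^*$. Take real functions $\zeta_n\in C_c^\infty(E_{n+1})$ with $\zeta_n=1$ in $E_n$ and $|D^j\zeta_n|\le C2^{jn}$ for $j\le m$. Set
\[
M_n:=\|\zeta_nu\|_{H^m(\bR^d)},\qquad M_*:=\|u\|_{L_2(A_1^*)}.
\]

Testing the equation with $\zeta_n^2u$ gives $\fa[u,\zeta_n^2u]=0$. The difference $\fa[\zeta_nu,\zeta_nu]-\fa[u,\zeta_n^2u]$ is a sum of integrals over $E_{n+1}$. Each contains one derivative of $u$ of order at most $m$ and one of order at most $m-1$, with a coefficient bounded by $C2^{2mn}$. Since $u=\zeta_{n+1}u$ in $E_{n+1}$, \eqref{eqn-coercive} and the interpolation inequality yield
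\begin{align*}
M_n^2&\le C2^{2mn}M_{n+1}\|\zeta_{n+1}u\|_{H^{m-1}(\bR^d)}+CM_*^2\\
&\le C2^{2mn}M_{n+1}^{2-1/m}M_*^{1/m}+CM_*^2.
\end{align*}
By Young's inequality, with $\theta=2^{-4m^2-1}$,
\[
M_n^2\le\theta M_{n+1}^2+C2^{4m^2n}M_*^2.
\]
We iterate this inequality. Since $M_n\le C2^{mn}\|u\|_{H^m(\bR^d)}$, we have $\theta^nM_n^2\to0$. Therefore
\[
\|D^mu\|_{L_2(A_1)}^2\le CM_0^2\le C\sum_{n=0}^\infty2^{-n}M_*^2\le CM_*^2.
\]
\qed

\end{document}
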